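\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\|#1\|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Large data scattering for Vlasov-Poisson]{Large data modified scattering for the repulsive Vlasov-Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study solutions of arbitrary size of the repulsive Vlasov-Poisson system in three dimensions. Without symmetry or smoothness, we prove that the distribution function converges locally along logarithmically corrected trajectories. The limit accounts for all the mass, except that of the particles whose final velocity lies in a set of Hausdorff dimension at most two. For compactly supported axisymmetric solutions no mass is lost, and away from the axis the convergence is locally uniform and the field decays at the optimal rate. This extends the scattering map to large data.

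The main tool is a Morawetz inequality centered on one particle, which is then averaged over the particles.
\end{abstract}
\maketitle

\section{Introduction}

A collisionless gas of particles of equal charge is described by a density $f(t,x,v)\ge0$ on $\R\times\R^3\times\R^3$ which solves the repulsive Vlasov-Poisson system
\begin{equation}\label{VP}
(\partial_t+v\cdot\nabla_x+E\cdot\nabla_v)f=0,\qquad E=K*\rho,\qquad \rho=\int f\,dv,\qquad K(x)=\frac{x}{4\pi|x|^3}.
\end{equation}

Solutions are global for large data \cite{LP,Pf,Sch}. Small solutions disperse \cite{BD} and exhibit modified scattering \cite{CK,IPWW}. Flynn, Ouyang, Pausader and Widmayer \cite{FOPW} constructed the modified wave operators and, for small data, the scattering map. They asked for a topology in which this map is an endomorphism, and for the behavior of large solutions of \eqref{VP}. The first question was answered by Bigorgne \cite{Big}. This paper concerns the second.

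For large data, modified scattering is known for spherically symmetric solutions \cite{Ho90,Pan1} and near solutions already known to scatter \cite{Big}. It also holds under the a priori assumption $\norm{E(t)}_{L^\infty}\lesssim t^{-\alpha}$ for some $\alpha>5/3$ \cite{Pan2}. The unconditional results are of a different kind. Illner and Rein \cite{IR} and Perthame \cite{Per} proved that
\begin{equation}\label{IRP}
\iint|x-tv|^2f\,dxdv+t^2\norm{E(t)}_{L^2}^2\lesssim t .
\end{equation}
This leads to slow pointwise decay of $E$ (see \cite{Yang}), and Wang \cite{Wang} recently showed that the velocity support stays bounded. For axisymmetric solutions, Schaeffer \cite{SchCyl} showed that almost every particle escapes to infinity.

We prescribe data at $t=1$ and assume
\begin{equation}\label{data}
0\le f_1\in L^1\cap L^\infty(\R^6),\qquad \iint|x-v|^2f_1\,dxdv<\infty .
\end{equation}
By a \emph{strong solution} we mean a solution with $\rho\in L^\infty([1,T]\times\R^3)$ for all $T$ which is constant along the characteristics $\dot X=V$, $\dot V=E(t,X)$. The field is then bounded and log-Lipschitz on bounded time intervals, so the characteristics form a flow of measure preserving homeomorphisms. A unique strong solution exists, for instance, whenever $f_1$ is bounded and compactly supported \cite{LP,Loe}. We write $x_\perp=(x_1,x_2)$, and call $f_1$ \emph{axisymmetric} if $f_1(Ox,Ov)=f_1(x,v)$ for all rotations $O$ about the $x_3$-axis.

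\begin{theorem}\label{main}
Let $f$ be a strong solution of \eqref{VP} with data \eqref{data}. As $t\to\infty$, the velocity distribution $\int f(t,x,v)\,dx$ converges weakly to a measure $\nu$ of the same mass. Let $E_\infty=K*\nu$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item (Modified scattering) We have $t^2E(t,t\,\cdot)\to E_\infty$ in $L^1_{loc}$, and there is $f_\infty\in L^1\cap L^\infty$ such that
\begin{equation}\label{scat}
f(t,x+tv-\ln(t)E_\infty(v),v)\to f_\infty(x,v)
\end{equation}
in $L^s_{loc}(\R^6)$ for all $1\le s<\infty$.

\item (Completeness outside a set of dimension two) There is a Borel set $\Sigma\subset\R^3$ of Hausdorff dimension at most $2$ such that
\begin{equation}\label{decomp}
\nu=\Big(\int f_\infty(x,v)\,dx\Big)dv+\nu|_\Sigma .
\end{equation}
Almost every particle whose final velocity $v_\infty$ is not in $\Sigma$ satisfies, for some $x_\infty\in\R^3$,
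\begin{equation}\label{traj}
V(t)\to v_\infty,\qquad X(t)-tV(t)+\ln(t)E_\infty(v_\infty)\to x_\infty .
\end{equation}
The convergence \eqref{scat} holds in $L^s(\R^6)$ for all $1\le s<\infty$ if and only if $\nu$ is absolutely continuous. This is the case if $\iint|x-tv|^2f\,dxdv\lesssim t^\kappa$ for some $\kappa<2/3$. In all cases, $\nu$ vanishes on sets of finite length.

\item (Axisymmetric solutions) Suppose that $f_1$ is continuous, compactly supported and axisymmetric. Then $\nu=(\int f_\infty dx)\,dv$, and \eqref{scat} holds in $L^s(\R^6)$ for all $1\le s<\infty$ and locally uniformly on $\{v_\perp\ne0\}$. Moreover, for every $\eta>0$,
\begin{equation}\label{decay}
|E(t,x)|\lesssim_\eta t^{-2},\qquad \rho(t,x)\lesssim_\eta t^{-3}\qquad\text{for }|x_\perp|\ge\eta t .
\end{equation}
\end{enumerate}
\end{theorem}

The wave operator of \cite[Theorem 1.1(ii)]{FOPW} needs no smallness. For every $f_{-\infty}=\mu^2$ with $\mu\in C_c^\infty(\R^6)$, it provides a unique global solution $f$ such that, locally uniformly,
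\[
f(t,x+tv+\ln|t|\,E_{-\infty}(v),v)\to f_{-\infty}(x,v)\quad\text{as }t\to-\infty,\qquad E_{-\infty}=K*\int f_{-\infty}\,dx .
\]

\begin{corollary}[Scattering map]\label{cor}
Theorem \ref{main} applies to this solution. It defines a map $\mathcal S:f_{-\infty}\mapsto f_\infty$ on data of any size, which does not increase the $L^s$ norms, $1\le s<\infty$. If $\mu$ is axisymmetric, then part (iii) applies and these norms are preserved.
\end{corollary}

\begin{remark}
Some comments are in order.
\begin{enumerate}[leftmargin=*]
\item To our knowledge, parts (i) and (ii) are the first scattering statements for \eqref{VP} without smallness, symmetry or an assumed decay rate. Part (iii) replaces spherical symmetry by invariance under a one-parameter group, and puts no lower bound on the angular momentum.
\item No derivative of $f_1$ is used. On the other hand, we need a second moment, which \cite{FOPW} does not, and our topology of convergence is weaker than those of \cite{FOPW,Big}.
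\item Without symmetry we do \emph{not} prove that $\nu(\Sigma)=0$, or even that $f_\infty\neq0$. In part (iii) we do not prove \eqref{decay} up to the axis.
\end{enumerate}
\end{remark}

\subsubsection*{Ideas of the proof}
Pointwise bounds on the field are out of reach in general, so we estimate it on average over families of trajectories. By Liouville's theorem, trajectories with small $|X-tV|$ have small spatial density. The Coulomb kernel can then be integrated against them, whatever the source of the field may be.

For (i) we apply this to test particles sent backwards from time $t$. This is Cook's method with the logarithmic correction of Dollard \cite{Dol}. Two such trajectories are compared with a maximal function, as in Crippa and De Lellis \cite{CDL}.

For (ii) we must follow the actual particles, for which \eqref{IRP} only gives $|X-tV|\lesssim t^{1/2}$ on average. We lower this exponent with a Morawetz inequality centered on a particle. The multiplier is the one of the moment lemmas of Lions and Perthame \cite{LP2}. Since the interaction is repulsive, the acceleration of the surrounding particles contributes with a good sign and need not be estimated. The splitting by distance and relative velocity goes back to \cite{Pf,Sch}. Averages of the force accumulated along characteristics are also used in \cite{Kat}, for global existence.

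For (iii), conservation of angular momentum makes the problem two dimensional away from the axis. An argument of Horst \cite{Ho82} controls the motion transverse to the axis. The remaining estimate is critical, and it closes because the potential energy prevents charge from concentrating on circles.

\subsubsection*{Open problems}
\begin{itemize}[leftmargin=*]
\item Is $\nu$ always absolutely continuous? By (ii), it suffices to lower the exponent $1$ in the first term of \eqref{IRP} below $2/3$. Heuristically, the scenario to exclude is an endless fragmentation into clouds of density $t^{-2}$ and diameter between $t^{1/3}$ and $t^{1/2}$.
\item Does \eqref{decay} hold for all $x$, at least in the axisymmetric case?
\end{itemize}

\subsection{Pseudo-Conformal Variables}
We use the phase space variables of \cite{FOPW}, up to a sign, but we do not invert time. A characteristic is labeled by its position $y\in\R^6$ at $t=1$, and we set $dm=f_1(y)\,dy$. Let
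\[
q=X/t,\qquad p=tV-X,\qquad \varrho(t,q)=t^3\rho(t,tq),\qquad F(t,q)=t^2E(t,tq)=K*\varrho(t).
\]
Then
\begin{equation}\label{char}
\dot q=t^{-2}p,\qquad \dot p=t^{-1}F(t,q),\qquad V=q+p/t .
\end{equation}
We write $g(t,q,p)$ for $f$ in these variables, so that $\varrho=\int g\,dp$. The maps $y\mapsto(q,p)$ and $y\mapsto(V,p)$ preserve Lebesgue measure. Hence, for any Borel set $Y$ of labels,
\begin{equation}\label{Liou}
|p(t)|\le R\ \text{ on }Y\quad\Longrightarrow\quad q(t)_\#(\mathbf 1_Ydy)\ \text{ and }\ V(t)_\#(\mathbf 1_Ydy)\ \text{ have density}\lesssim R^3 .
\end{equation}
The same holds with $dm$ in place of $dy$.

Implicit constants may depend on $f_1$, balls are open, and $a=1/100$ throughout. A finite measure $\omega$ on $\R^3$ has \emph{growth $D$} if $\omega(B(z,r))\lesssim r^D$ for all $z$ and $r$.

\section{The Force Field}

\subsection{The Asymptotic Field}
We first recall \eqref{IRP} and its direct consequences.

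\begin{lemma}\label{lem:basic}
For $t\ge1$,
\begin{equation}\label{energy}
\int|p(t)|^2dm\lesssim t,\qquad\norm{F(t)}_{L^2}\lesssim1,\qquad\norm{\varrho(t)}_{L^{5/3}}\lesssim t^{3/5}.
\end{equation}
The limit $v_\infty=\lim_{t\to\infty}q(t)$ exists $m$-a.e., and
\begin{equation}\label{vinf}
\norm{q(t)-v_\infty}_{L^2(m)}+\norm{V(t)-v_\infty}_{L^2(m)}\lesssim t^{-1/2}.
\end{equation}
With $\nu:=(v_\infty)_\#m$, every compactly supported Lipschitz function $\phi$ satisfies
\begin{equation}\label{cap}
\Big|\int\phi\,\varrho(t)\,dq\Big|+\Big|\int\phi\,d\nu\Big|\lesssim\norm{\nabla\phi}_{L^2}.
\end{equation}
In particular, $\nu$ vanishes on Borel sets of finite $\mathcal H^1$ measure.
\end{lemma}

\begin{proof}
On bounded time intervals, $\varrho$, $F$ and $\int|p|^2dm$ are bounded, so $j=\int pg\,dp$ is bounded in $L^2$. From $\partial_t\varrho+t^{-2}\operatorname{div}j=0$ and \eqref{char} we get
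\[
\frac d{dt}\norm F_{L^2}^2=-\frac2{t^2}\int j\cdot F\,dq,\qquad\frac d{dt}\int|p|^2dm=\frac2t\int j\cdot F\,dq .
\]
Thus $t^{-1}\int|p|^2dm+\norm F_{L^2}^2$ is nonincreasing. Together with $\varrho^{5/3}\lesssim\int|p|^2g\,dp$, this gives \eqref{energy}. Integrating $\dot q=p/t^2$ gives the limit $v_\infty$ and \eqref{vinf}.

The bound \eqref{cap} follows from $\varrho=\operatorname{div}F$ and from letting $t\to\infty$. It shows that $\nu$ vanishes on compact sets of zero Newtonian capacity. These include the compact sets of finite $\mathcal H^1$ measure \cite[\S4.7]{EG}, and we conclude by inner regularity.
\end{proof}

By \eqref{vinf}, $\nu$ is the measure of Theorem \ref{main}. We set $E_\infty=K*\nu$ where the integral converges absolutely, and $E_\infty=0$ on the remaining null set.

For $\lambda>0$ let $k_\lambda(z)=|z|^{-2}\mathbf 1_{|z|\le\lambda}$. A smooth cutoff splits $K$ into a part bounded by $k_\lambda$ and a part with gradient $O(\lambda^{-3})$. Since $\varrho(t)\,dq=q(t)_\#m$, we deduce from \eqref{vinf} that for all $\xi,v\in\R^3$,
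\begin{equation}\label{split}
\begin{split}
&|F(t,\xi)-E_\infty(v)|+|E_\infty(\xi)-E_\infty(v)|\\
&\qquad\lesssim k_\lambda*(\varrho(t)+\nu)(\xi)+k_\lambda*\nu(v)+\lambda^{-3}\big(|\xi-v|+t^{-1/2}\big).
\end{split}
\end{equation}

\begin{lemma}\label{lem:avg}
Let $t\ge1$ and $2<D\le3$. Let $n$ be a measure of mass at most $N$, and let $\xi,v$ be measurable maps into $\R^3$ such that
\[
\xi_\#n\le Nt^{3a}dq,\qquad v_\#n(B(z,r))\le Nr^D\ \text{ for all }z,r,\qquad|\xi-v|\le Nt^{-1/2}.
\]
Then
\[
\int\big(|F(t,\xi)-E_\infty(v)|+|E_\infty(\xi)-E_\infty(v)|\big)\,dn\lesssim_{N,D}t^{-(D-2)/16}.
\]
\end{lemma}

\begin{proof}
Uniformly in $z$, we have $\int k_\lambda(\xi-z)\,dn\lesssim t^{3a}\lambda$ and $\int k_\lambda(v-z)\,dn\lesssim\lambda^{D-2}$. By Fubini's theorem, the integral of \eqref{split} is $\lesssim t^{3a}\lambda+\lambda^{D-2}+\lambda^{-3}t^{-1/2}$. Take $\lambda=t^{-1/8}$.
\end{proof}

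\subsection{A Morawetz Inequality Along a Curve}

\begin{lemma}\label{lem:Mor}
Let $T\ge1$ and $\delta>0$. Let $(Q,P)$ be a Lipschitz curve on $[T,2T]$ with $\dot Q=P/t^2$, and let $B$ be a ball containing $B(Q(t),2\delta)$ for all $t\in[T,2T]$. Then for $0<b\le\delta$,
\begin{equation}\label{Mor}
\int_T^{2T}\iint_{|q-Q|\le b}|p-P|^2g\,dqdp\,\frac{dt}{t^2}\lesssim b\,\mathcal M,
\end{equation}
where
\[
\begin{split}
\mathcal M={}&\sum_{t\in\{T,2T\}}\iint_{q\in B}|p-P|\,g\,dqdp+\frac1\delta\int_T^{2T}\!\!\int_B\Big(\int|p-P|^2g\,dp+t|F|^2\Big)dq\,\frac{dt}{t^2}\\
&+\Big(\sup_{T\le t\le2T}\int_B\varrho(t)\,dq\Big)\int_T^{2T}|\dot P|\,dt .
\end{split}
\]
\end{lemma}

\begin{proof}
Let $\psi(z)=\chi(z/\delta)(b^2+|z|^2)^{1/2}$, where $\chi\in C_c^\infty(B(0,2))$ equals $1$ on $B(0,1)$. Then $|\nabla\psi|\lesssim1$, and $|\nabla^2\psi|\lesssim\delta^{-1}$ for $|z|\ge\delta$. For $|z|\le\delta$, the eigenvalues of $\nabla^2\psi$ are $\psi^{-1}$, $\psi^{-1}$ and $b^2\psi^{-3}$. Hence
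\[
0\le\nabla^2\psi\le\tfrac12\Delta\psi\,\mathrm{Id}\quad\text{for }|z|\le\delta,\qquad\nabla^2\psi\gtrsim b^{-1}\mathrm{Id}\quad\text{for }|z|\le b .
\]
Let $J(t)=\int\nabla\psi(q-Q)\cdot(p-P)\,dm$. With $\psi$ evaluated at $q-Q$, \eqref{char} gives
\[
\dot J=\frac1{t^2}\int\nabla^2\psi(p-P,p-P)\,dm+\frac1t\int\nabla\psi\cdot F\varrho\,dq-\dot P\cdot\int\nabla\psi\,\varrho\,dq .
\]
Since $F$ is a gradient with divergence $\varrho$, we have $\varrho F=\operatorname{div}(F\otimes F)-\frac12\nabla|F|^2$. Therefore
\[
\int\nabla\psi\cdot F\varrho\,dq=\int\Big(\tfrac12\Delta\psi\,|F|^2-\nabla^2\psi(F,F)\Big)dq\ge-\frac C\delta\int_B|F|^2dq .
\]
Integrating $\dot J$ over $[T,2T]$ gives \eqref{Mor}.
\end{proof}

\section{Modified Scattering}

Let
\[
\Theta_t(y)=\big(\ln(t)E_\infty(V)-p,\ V\big)(t,y),\qquad\Omega_t=\Theta_t^{-1}.
\]
These are measure preserving Borel bijections of $\R^6$, and the left side of \eqref{scat} equals $f_1\circ\Omega_t$.

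\begin{proposition}\label{prop:Cook}
As $t\to\infty$, $\Omega_t$ converges locally in measure to a map $\Omega$ with $\Omega_\#(dxdv)\le dy$. For every $h\in L^1(\R^6)$, we have $h\circ\Omega_t\to h\circ\Omega$ in $L^1_{loc}$.
\end{proposition}

\begin{proof}
Fix $N$ and let $W=\{w=(x,v):|x|,|v|,|E_\infty(v)|\le N\}$. Constants may depend on $N$. Put $\bar p(\tau)=\ln(\tau)E_\infty(v)-x$, and let $T$ be so large that $|\bar p(\tau)|+1\le\tau^a$ on $W$ for $\tau\ge T$. For $t\ge T$, let $(q^t,p^t)(\tau)$ be the characteristic with label $\Omega_t(w)$. Thus $p^t(t)=\bar p(t)$ and $q^t(t)=v-\bar p(t)/t$.

\emph{Step 1: Backward trajectories.} Let $\theta^t(w)$ be the smallest $\theta\in[T,t]$ such that $|p^t-\bar p|\le1$ on $[\theta,t]$. For $\theta^t\le\tau\le t$,
\begin{equation}\label{tube}
|p^t(\tau)|\le\tau^a,\qquad|q^t(\tau)-v|\le3\tau^{a-1}.
\end{equation}
By \eqref{Liou}, Lemma \ref{lem:avg} applies at time $\tau$ with $D=3$, $\xi=q^t(\tau)$, and $n$ the Lebesgue measure on $\{w\in W:\theta^t(w)\le\tau\}$. Since $\partial_\tau(p^t-\bar p)=\tau^{-1}(F(\tau,q^t)-E_\infty(v))$, we obtain
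\begin{equation}\label{Cook}
\int_W|p^t-\bar p|\big(\max\{\tau,\theta^t\}\big)\,dw\lesssim\tau^{-1/16},\qquad T\le\tau\le t .
\end{equation}
For $\tau=T$, the integrand equals $1$ wherever $\theta^t>T$. So $\theta^t=T$ outside a subset of $W$ of measure $O(T^{-1/16})$.

\emph{Step 2: Comparison of two trajectories.} Let $T\le t\le t'$ and $W'=\{w\in W:\theta^t=\theta^{t'}=T\}$. Put $\zeta=q^t-q^{t'}$ and $\pi=p^t-p^{t'}$. By \eqref{tube} and \eqref{Cook},
\[
|\zeta(t)|\le6t^{a-1}\ \text{ on }W',\qquad\norm{\pi(t)}_{L^1(W')}\lesssim t^{-1/16}.
\]
Let $U(\tau,\cdot)$ be a large multiple of the Hardy--Littlewood maximal function of $\nabla F(\tau)$. As $F(\tau)$ is continuous, for all $q,q'$ we have
\[
|F(\tau,q)-F(\tau,q')|\le|q-q'|\,\big(U(\tau,q)+U(\tau,q')\big).
\]
The Calder\'on--Zygmund inequality and \eqref{energy} give $\norm{U(\tau)}_{L^{5/3}}\lesssim\tau^{3/5}$. Set $u(\tau)=U(\tau,q^t(\tau))+U(\tau,q^{t'}(\tau))$. By \eqref{Liou}, \eqref{tube} and H\"older's inequality,
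\[
\norm{u(\tau)}_{L^1(W')}\lesssim\tau^{3/5}(\tau^{3a})^{3/5}\le\tau^{2/3},\qquad T\le\tau\le t .
\]
With $Z(\tau)=\sup_{[\tau,t]}|\pi|$, the equations \eqref{char} give
\[
|\zeta(\tau)|\le|\zeta(t)|+\frac{Z(\tau)}\tau,\qquad Z(\tau)\le|\pi(t)|+\int_\tau^tu\,|\zeta|\,\frac{d\tau'}{\tau'} .
\]
By Gr\"onwall's lemma,
\[
Z(T)\le\Big(|\pi(t)|+6t^{a-1}\int_T^tu\,\frac{d\tau}\tau\Big)\exp\Big(\int_T^tu\,\frac{d\tau}{\tau^2}\Big).
\]
The first factor is $O(t^{-1/16})$ in $L^1(W')$. The second is at most $e$ outside a set of measure $O(T^{-1/3})$.

\emph{Step 3: Conclusion.} By \eqref{tube}, at time $T$ all these trajectories lie in a compact set independent of $t$ and $t'$. On this set the flow from time $T$ to time $1$ is uniformly continuous. Hence for every $\varepsilon>0$,
\[
\limsup_{t,t'\to\infty}\big|\{w\in W:|\Omega_t(w)-\Omega_{t'}(w)|>\varepsilon\}\big|\lesssim T^{-1/16}.
\]
Since $T$ and $N$ are arbitrarily large, $\Omega_t$ converges locally in measure to some $\Omega$. For $h\in C_c$, dominated convergence gives $h\circ\Omega_t\to h\circ\Omega$ in $L^1_{loc}$, and Fatou's lemma gives $\norm{h\circ\Omega}_{L^1}\le\norm h_{L^1}$. Thus $\Omega_\#(dxdv)\le dy$, and the convergence extends to $h\in L^1$ by density.
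\end{proof}

From now on, $f_\infty:=f_1\circ\Omega$.

\section{Completeness}

For $N\in\mathbb N$, define the closed sets $\Gamma_N$ and the exceptional set $\Sigma$ by
\[
\Gamma_N=\{v:\ \nu(B(v,r))\le Nr^{2+1/N}\text{ for all }r>0\},\qquad\Sigma=\R^3\setminus\bigcup_N\Gamma_N .
\]
The measure $\nu|_{\Gamma_N}$ has growth $2+1/N$. If $v\in\Sigma$ and $D>2$, then $\limsup_{r\to0}r^{-D}\nu(B(v,r))=\infty$. By the Vitali covering lemma,
\begin{equation}\label{dim}
\mathcal H^D(\Sigma)=0\qquad\text{for all }D>2 .
\end{equation}

\subsection{The Mean Acceleration}
For a Borel set $G$ of labels, let $\nu_G=(v_\infty)_\#(m|_G)$. We also set
\[
A_T(y)=|p(T)|+T|q(T)-v_\infty|,\qquad\Delta_T(y)=\int_T^{2T}|\dot p|\,dt .
\]
The following is the main estimate.

\begin{proposition}\label{prop:kick}
Assume that $\nu_G$ has growth $D\in(0,3]$, with $D\ne2$. Let $1\le R\le T$ and $\delta=R/T$. Then, with a constant independent of $R$ and $T$,
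\begin{equation}\label{kick}
\int_{G\cap\{A_T\le R\}}\min\{\Delta_T,R\}\,dm\lesssim1+\delta^{D-2}+\min\Big\{R^3\delta,\ R\,\delta^{\frac{D-2}2}\big(1+RT^{-\frac12}\big)\Big\}.
\end{equation}
\end{proposition}

\begin{proof}
Let $G'=G\cap\{A_T\le R\}$. For $y\in G'$, let $\theta(y)$ be the largest time in $[T,2T]$ with $\int_T^\theta|\dot p|\,dt\le R$. We let the particle move freely after this time, setting
\[
P(t)=p(\min\{t,\theta\}),\qquad Q(t)=q(T)+\int_T^tP\,\frac{d\tau}{\tau^2}.
\]
On $[T,2T]$ we have $|P|\le2R$ and $|Q-v_\infty|\le2\delta$. Moreover,
\begin{equation}\label{three}
\min\{\Delta_T,R\}=\int_T^{2T}|\dot P|\,dt\le\int_T^\theta\int\frac{\varrho(t,z)}{|z-Q|^2}\,dz\,\frac{dt}t .
\end{equation}
We integrate this over $G'$ and split according to the size of $|z-Q|$.

\emph{Step 1: Far and near sources.} For $r\ge\delta$ and all $z,t$, the growth assumption gives
\[
m\{y\in G':|Q(t)-z|\le r\}\lesssim\min\{1,r^D\}.
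\]
By Fubini's theorem, the region $|z-Q|>\delta$ contributes $O(1+\delta^{D-2})$.

For $t\le\theta$, the curve $(Q,P)$ is the true characteristic, and \eqref{Liou} applies. So for any $b_0>0$, the region $|z-Q|\le b_0$ contributes $O(R^3b_0)$. The choice $b_0=\delta$ proves the first bound in \eqref{kick}.

\emph{Step 2: Averaging the Morawetz inequality.} Let $\mathcal M(y)$ be the quantity in Lemma \ref{lem:Mor} for the curve $(Q,P)$ and the ball $B_y=B(v_\infty(y),4\delta)$. We claim that
\begin{equation}\label{Mavg}
\int_{G'}\mathcal M\,dm\lesssim H:=\delta^D(R+T/R).
\end{equation}
For every finite positive measure $\omega$,
\[
\int_G\omega(B_y)\,dm(y)=\int\nu_G(B(z,4\delta))\,d\omega(z)\lesssim\delta^D\omega(\R^3).
\]
Using $|P|\le2R$ and \eqref{energy}, the first two terms of $\mathcal M$ therefore contribute at most a constant times
\[
\delta^D(T^{1/2}+R)+\delta^{D-1}(1+R^2/T)\lesssim H .
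\]
For the third term, let $\ell(y')$ be the length of the path $q([T,2T],y')$. By \eqref{energy}, $\int\ell\,dm\lesssim T^{-1/2}$. The quantity $\sup_t\int_{B_y}\varrho(t)$ is at most the mass of the labels $y'$ whose path meets $B_y$. The $4\delta$-neighborhood of a path of length $\ell$ is covered by $O(1+\ell/\delta)$ balls of radius $5\delta$, so its $\nu_G$ measure is $O(\delta^D(1+\ell/\delta))$. By Fubini's theorem, the third term contributes at most a constant times
\[
R\,\delta^D(1+T^{-1/2}/\delta)=\delta^D(R+T^{1/2})\lesssim H .
\]
This proves \eqref{Mavg}.

\emph{Step 3: Intermediate sources.} Let $b_0=(TH)^{1/2}R^{-5/2}$. The region $b_0<|z-Q|\le\delta$ is covered by the shells $b/2<|z-Q|\le b$ with $b=2^{-k}\delta\ge b_0$, $k\ge0$. Since $g$ is bounded, for every $w>0$,
\[
\int_{|z-Q|\le b}\varrho\,dz\lesssim b^3w^3+w^{-2}\iint_{|z-Q|\le b}|p-P|^2g(t,z,p)\,dzdp .
\]
By \eqref{Mor} and \eqref{Mavg}, one shell contributes $O(bw^3+THb^{-1}w^{-2})$. With $w=R(b_0/b)^{2/5}$, both terms equal $R^3b_0(b_0/b)^{1/5}$. We sum over $b$ and add the near region from Step 1. The total is at most a constant times
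\[
R^3b_0=(THR)^{1/2}=R\,\delta^{\frac{D-2}2}(1+R^2/T)^{1/2},
\]
which gives the second bound.
\end{proof}

\subsection{Improving the Growth Exponent}
Define
\[
\beta(y)=\limsup_{T\to\infty,\ T\in2^{\mathbb N}}\frac{\ln(1+A_T(y))}{\ln T}.
\]
By Lemma \ref{lem:basic}, $\int A_T^2\,dm\lesssim T$. Chebyshev's inequality and the Borel--Cantelli lemma then give $\beta\le1/2$ a.e. Here and below, ``a.e.'' refers to $m$.

\begin{lemma}\label{lem:improve}
Let $G$ be as in Proposition \ref{prop:kick} and let $0\le\gamma<\alpha<1$. Suppose that the right side of \eqref{kick} is $O(T^\gamma)$ for $R=T^\alpha$. Then a.e.\ $y\in G$ with $\beta(y)<\alpha$ satisfies $|p(t)|\lesssim_{y,\gamma'}t^{\gamma'}$ for all $\gamma'>\gamma$. In particular $\beta(y)\le\gamma$.
\end{lemma}

\begin{proof}
Let $\gamma<\gamma'<\alpha$. The set $G\cap\{A_T\le T^\alpha\}\cap\{\Delta_T>T^{\gamma'}\}$ has mass $O(T^{\gamma-\gamma'})$, which is summable over dyadic $T$. If $\beta(y)<\alpha$, then $A_T(y)\le T^\alpha$ for all large dyadic $T$. So for a.e.\ such $y\in G$, we have $\Delta_T\le T^{\gamma'}$ for all large dyadic $T$. Summing gives $|p(t)|\lesssim_yt^{\gamma'}$, and then $|q(t)-v_\infty|\lesssim_yt^{\gamma'-1}$.
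\end{proof}

\begin{proposition}\label{prop:dich}
For a.e.\ $y$ the following hold.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item If $v_\infty(y)\notin\Sigma$, then $|p(t,y)|\lesssim_yt^a$.
\item If $v_\infty(y)\in\Sigma$, then $1/3\le\beta(y)\le1/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $G=\{v_\infty\in\Gamma_N\}$, $D=2+1/N$ and $\varepsilon=(D-2)/20\le1/20$. For $R=T^\alpha$ with $0<\alpha\le\frac12+\varepsilon$, we have
\[
R\,\delta^{\frac{D-2}2}(1+RT^{-\frac12})\le2T^{\alpha-10\varepsilon(1-\alpha)+\varepsilon}\le2T^{\alpha-3\varepsilon}.
\]
So Lemma \ref{lem:improve} applies with $\gamma=(\alpha-3\varepsilon)_+$. Letting $\alpha$ decrease to $\beta(y)$ through rational values gives $\beta\le(\beta-3\varepsilon)_+$, hence $\beta=0$ a.e.\ on $G$. One more application, with $\alpha=\varepsilon$ and $\gamma=0$, proves (a).

(b) Fix $\alpha\in(0,1/3)$ with $\alpha\ne1/4$, and fix $T_0$. Let $G$ be the set where $A_T\le T^\alpha$ for all dyadic $T\ge T_0$. For such $T$ and $\delta=T^{\alpha-1}$, \eqref{Liou} gives
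\[
\nu_G(B(z,\delta))\le m\{y\in G:q(T)\in B(z,2\delta)\}\lesssim T^{3\alpha}\delta^3=\delta^D,\qquad D=3-\frac{3\alpha}{1-\alpha}.
\]
So $\nu_G$ has growth $D$. Every $y$ with $\beta(y)<\alpha$ belongs to $G$ for some $T_0$.

If $\alpha<1/4$, then $D>2$, and $\nu_G(\Sigma)=0$ by \eqref{dim}. Thus a.e.\ $y$ with $\beta(y)<1/4$ has $v_\infty\notin\Sigma$.

If $\alpha>1/4$, then $\delta^{D-2}=R^3\delta=T^{4\alpha-1}$ for $R=T^\alpha$, and Lemma \ref{lem:improve} applies with $\gamma=4\alpha-1$. Letting $\alpha$ decrease to $\beta(y)$, we get $\beta\le4\beta-1$ a.e.\ on $\{1/4\le\beta<1/3\}$. This inequality forces $\beta\ge1/3$, so that set is null.
\end{proof}

\subsection{Identification of the Limit}

\begin{proposition}\label{prop:ident}
Almost every $y$ with $v_\infty(y)\notin\Sigma$ satisfies \eqref{traj}, and \eqref{decomp} holds.
\end{proposition}

\begin{proof}
Let $\mathcal G=\{v_\infty\notin\Sigma\}$. By Proposition \ref{prop:dich}(a), up to a null set, $\mathcal G$ is the union of the sets
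\[
G_N=\{y:\ v_\infty\in\Gamma_N,\ |p(t)|\le Nt^a\text{ for all }t\ge1\}.
\]
On $G_N$ we have $|q(t)-v_\infty|+|V(t)-v_\infty|\lesssim_Nt^{a-1}$. By \eqref{Liou}, Lemma \ref{lem:avg} applies with $n=m|_{G_N}$, $v=v_\infty$, and either $\xi=q(t)$ or $\xi=V(t)$. The first choice gives
\[
\int_{G_N}\int_1^\infty|F(t,q(t))-E_\infty(v_\infty)|\,\frac{dt}t\,dm<\infty .
\]
So $\ln(t)E_\infty(v_\infty)-p(t)$ converges a.e.\ on $\mathcal G$ to some $x_\infty$, which proves \eqref{traj}. The second choice gives $\ln(t)(E_\infty(V(t))-E_\infty(v_\infty))\to0$ in $L^1(m|_{G_N})$. Therefore $\Theta_t\to(x_\infty,v_\infty)$ in $m$-measure on $\mathcal G$.

Write $f_1=h+h'$ with $h=f_1\mathbf 1_{\mathcal G}$. For $\phi\in C_c(\R^6)$, Proposition \ref{prop:Cook} gives
\[
\int\phi\cdot(h\circ\Omega)\,dxdv=\lim_{t\to\infty}\int_{\mathcal G}\phi\circ\Theta_t\,dm=\int_{\mathcal G}\phi(x_\infty,v_\infty)\,dm .
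\]
Hence the velocity marginal of $h\circ\Omega$ is $\nu|_{\R^3\setminus\Sigma}$. For $0\le\phi\in C_c(\R^3)$, Fatou's lemma and \eqref{vinf} give
\[
\int\phi(v)\,(h'\circ\Omega)\,dxdv\le\lim_{t\to\infty}\int_{\R^6\setminus\mathcal G}\phi(V(t))\,dm=\int_\Sigma\phi\,d\nu .
\]
The velocity marginal of $h'\circ\Omega$ is thus absolutely continuous and carried by the Lebesgue null set $\Sigma$, so it vanishes. Hence $f_\infty=h\circ\Omega$, and \eqref{decomp} follows.
\end{proof}

\section{Axisymmetric Solutions}

In this section $f_1$ is as in Theorem \ref{main}(iii), and $S=\operatorname{supp}f_1$. By uniqueness the solution is axisymmetric, so $q_1p_2-q_2p_1$ is conserved, and it is bounded on $S$. Write $r=|q_\perp|$. At a given point $q$, the support of $g(t,q,\cdot)$ therefore lies in a slab of width $O(1/r)$.

We regard $\sigma=r\varrho$ as a function on the half plane $\Pi$ of the variables $(r,q_3)$. For every $\lambda>0$,
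\begin{equation}\label{slab}
\sigma\lesssim\lambda^2+r\lambda^{-2}\int_{|p|>\lambda}|p|^2g\,dp .
\end{equation}
Optimizing in $\lambda$ gives $\sigma^2\lesssim r\int|p|^2g\,dp$. Hence
\begin{equation}\label{sigma}
\norm\sigma_{L^1(\Pi)}\lesssim1,\qquad\norm\sigma_{L^2(\Pi)}\lesssim t^{1/2}.
\end{equation}
Let $d$ be the distance in $\Pi$ from $(r',q_3')$ to $(r,q_3)$. Since
\[
\int_0^{2\pi}\frac{d\varphi}{d^2+2rr'(1-\cos\varphi)}=\frac{2\pi}{d\sqrt{d^2+4rr'}}\le\frac{2\pi}{d\,r},
\]
we have
\begin{equation}\label{ring}
r|F(t,q)|\le\int_\Pi\frac{\sigma(t,r',q_3')}d\,dr'dq_3' .
\end{equation}

\subsection{A Priori Estimates}

\begin{lemma}\label{lem:Horst}
We have $r|F(t,q)|\lesssim t^{3/5}$, and $|p_\perp(t)|\lesssim t^{4/5}$ on $S$.
\end{lemma}

\begin{proof}
Let $R=R(t)=2+\sup\{|p(\tau,y)|:y\in S,\ 1\le\tau\le t\}$. On $[1,t]$ we have $\sigma\lesssim R^2$ by \eqref{slab}. We also have $|q|\lesssim R$ on $S$, and $|F|\lesssim\norm\varrho_{L^\infty}^{2/3}\lesssim R^2$. Splitting \eqref{ring} at $d=R^{-2}$ and $d=1$ and using \eqref{sigma}, we find on $[1,t]$
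\begin{equation}\label{logF}
r|F|\lesssim t^{1/2}\ln R .
\end{equation}

Let $i\in\{1,2\}$. Along characteristics from $S$ we have $|F_i|\le h(q_i)$, where
\[
h(\xi)=C\min\{R^2,\ t^{1/2}\ln(R)/|\xi|\}\mathbf 1_{|\xi|\le CR},\qquad\int_\R h\lesssim t^{1/2}\ln^2R .
\]
We now argue as in \cite{Ho82}. Suppose $p_i(t)\ne0$. Go back to the last time at which $p_i$ vanishes, or to time $1$ if there is none. On the resulting interval $q_i$ is monotone and $\partial_\tau p_i^2=2\tau F_i\,\dot q_i$. Thus $p_i(t)^2\le C+2t\int h$, which gives
\begin{equation}\label{logp}
|p_\perp(t)|\lesssim t^{3/4}\ln R .
\end{equation}

It follows that $\varrho(t)\lesssim t^{3/2}R\ln^2R$, and so $|F(t)|\lesssim\norm{\varrho(t)}_{L^\infty}^{2/3}\lesssim tR^{3/4}$. Integrating \eqref{char} gives $R\lesssim tR^{3/4}$, that is, $R\lesssim t^4$. Insert this in \eqref{logF} and \eqref{logp}.
\end{proof}

As a consequence, $q_\perp(t)$ and $V_\perp(t)$ converge to a common limit, uniformly on $S$ and at the rate $t^{-1/5}$. Let $r_\infty(y)$ be the norm of this limit. It is continuous on $S$, so the sets $S_\eta=\{y\in S:r_\infty(y)\ge\eta\}$ are compact.

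\begin{lemma}\label{lem:off}
For every $\eta>0$, we have $|p(t)|\lesssim_\eta t^a$ on $S_{2\eta}$.
\end{lemma}

\begin{proof}
Let $\Lambda(y)=(r_\infty(y)-\eta)_+^{100}$ and $\mathcal N(t)=\sup_S\Lambda|p(t)|$. We claim that for $t$ large and all $y\in S$,
\begin{equation}\label{crit}
\Lambda(y)\,|F(t,q(t,y))|\lesssim_\eta t^a+(\ln t)^{-1/4}\mathcal N(t).
\end{equation}
We may assume $\Lambda(y)>0$, so that $\eta/2\le r(t,y)\lesssim1$. If $r_\infty(y)-\eta\le4t^{-a}$, then $\Lambda(y)\lesssim t^{-1}$, and \eqref{crit} follows from Lemma \ref{lem:Horst}.

Otherwise we use \eqref{ring}. The region $d\ge t^{-a}$ contributes $O(t^a)$. Let $\mathcal D=\{d<t^{-a}\}\subset\Pi$. For $t$ large, any particle $y'\in S$ located over $\mathcal D$ has $r_\infty(y')\ge r_\infty(y)-2t^{-a}$, hence $\Lambda(y')\ge2^{-100}\Lambda(y)$. By \eqref{slab},
\[
\norm\sigma_{L^\infty(\mathcal D)}\lesssim(\mathcal N(t)/\Lambda(y))^2 .
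\]
Next apply \eqref{cap} to the function $\phi$ which equals $1$ for $d\le t^{-a}$, vanishes for $d\ge t^{-a/2}$, and is affine in $\ln d$ in between. Since $\norm{\nabla\phi}_{L^2(\R^3)}^2\lesssim1/\ln t$, we get $\norm\sigma_{L^1(\mathcal D)}\lesssim(\ln t)^{-1/2}$. The planar inequality
\[
\int_{\mathcal D}\frac\sigma d\lesssim\norm\sigma_{L^1(\mathcal D)}^{1/2}\norm\sigma_{L^\infty(\mathcal D)}^{1/2}
\]
now proves \eqref{crit}.

For $t\ge t_0$ with $t_0$ large, \eqref{char} and \eqref{crit} give
\[
\mathcal N(t)\le\mathcal N(t_0)+\int_{t_0}^t\Big(C_\eta\tau^a+\frac a2\,\mathcal N(\tau)\Big)\frac{d\tau}\tau .
\]
Gr\"onwall's lemma yields $\mathcal N(t)\lesssim_\eta t^a$.
\end{proof}

\subsection{Convergence Away from the Axis}

\begin{proposition}\label{prop:axi}
The set $\Sigma$ is contained in the axis $\{v_\perp=0\}$, the bounds \eqref{decay} hold, and \eqref{scat} holds locally uniformly on $\{v_\perp\neq0\}$.
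\end{proposition}

\begin{proof}
Let $\mathcal C_\eta=\{q:|q_\perp|\ge\eta\}$. Here $\eta>0$ is arbitrary, constants depend on it, and $t$ is large.

\emph{Step 1: Decay.} The particles of $S$ located in $\mathcal C_\eta$ at time $t$ belong to $S_{\eta/2}$. So $\varrho(t)\lesssim t^{3a}$ on $\mathcal C_\eta$ by Lemma \ref{lem:off}. That lemma also gives $|q(t)-v_\infty|+|V(t)-v_\infty|\lesssim t^{a-1}$ on $S_\eta$. For $v\in\mathcal C_\eta$ and $\lambda$ small, choose $t$ with $t^{a-1}=\lambda$. Then \eqref{Liou} gives
\[
\nu(B(v,\lambda))\lesssim t^{3a}\lambda^3\le\lambda^{5/2}.
\]
Hence $\Sigma\cap\mathcal C_\eta=\emptyset$, and $E_\infty$ is bounded on $\mathcal C_\eta$. Now use \eqref{split} with $\lambda=t^{-1/8}$. For $\xi,v\in\mathcal C_\eta$ with $|\xi-v|\le t^{-1/2}$, it gives
\begin{equation}\label{unif}
|F(t,\xi)-E_\infty(v)|+|E_\infty(\xi)-E_\infty(v)|\lesssim t^{-1/16}.
\end{equation}
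In particular, $F$ is bounded and $E_\infty$ is continuous on $\mathcal C_\eta$. By \eqref{char} and \eqref{unif}, $\ln(t)E_\infty(v_\infty)-p(t)$ converges uniformly on $S_\eta$ to a limit $x_\infty$. Moreover $\Theta_t$ converges uniformly on $S_\eta$ to $\Theta=(x_\infty,v_\infty)$, which is therefore continuous. Finally, $|p-\ln(t)E_\infty(q)|\lesssim1$ on $S_\eta$, so $\varrho\lesssim1$ on $\mathcal C_\eta$. This proves \eqref{decay}.

\emph{Step 2: $\Theta$ is injective on $S_\eta$.} Suppose $\Theta(y)=\Theta(y')$, and let $\zeta$ and $\pi$ be the differences of the corresponding $q$ and $p$. Both tend to $0$. With $Z(t)=\sup_{\tau\ge t}|\pi(\tau)|$, we have $|\zeta(t)|\le Z(t)/t$. By Step 1, $F(t,\cdot)$ is log-Lipschitz on $\mathcal C_{\eta/2}$, uniformly in $t$. Therefore
\[
Z(t)\lesssim\int_t^\infty Z(\tau)\ln\frac1{Z(\tau)}\,\frac{\ln\tau}{\tau^2}\,d\tau .
\]
By Osgood's lemma, $Z(t)=0$ for $t$ large. So $y=y'$.

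\emph{Step 3: Local uniform convergence.} On $\{v_\perp\ne0\}$, define $\tilde f(w)=f_1(y)$ if $w=\Theta(y)$ for some $y\in S$ with $r_\infty(y)>0$, and $\tilde f(w)=0$ otherwise. Let $t_n\to\infty$ and $w_n\to w=(x,v)$ with $v_\perp\ne0$, and put $y_n=\Omega_{t_n}(w_n)$. We show that $f_1(y_n)\to\tilde f(w)$. This implies that $f_1\circ\Omega_t\to\tilde f$ locally uniformly, and so $\tilde f=f_\infty$ a.e. By passing to subsequences, it suffices to treat two cases.

Suppose first that $y_n\in S$ and $y_n\to y$. Then $r_\infty(y_n)\to|v_\perp|>0$, so $\Theta(y)=w$ by uniform convergence. Hence $f_1(y_n)\to f_1(y)=\tilde f(w)$.

Suppose next that $y_n\notin S$ for all $n$. We must show that $\tilde f(w)=0$. If not, then $w=\Theta(y)$ with $f_1(y)>0$, and some ball $B$ centered at $y$ has its closure in a set $S_\eta$. By Step 2, $\Theta(\partial B)$ is at a distance $2c>0$ from $w$. For $t$ large, $\Theta_t$ maps a neighborhood of $\bar B$ homeomorphically onto an open set, because $E_\infty$ is continuous off the axis. The open set $\Theta_t(B)$ meets $B(w,c)$, while its boundary $\Theta_t(\partial B)$ does not. Therefore $B(w,c)\subset\Theta_t(B)$. This gives $y_n\in B\subset S$ for large $n$, a contradiction.
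\end{proof}

It remains to assemble the results.

\begin{proof}[Proof of Theorem \ref{main}]
The existence of $\nu$ follows from Lemma \ref{lem:basic}. For (i), the convergence of the field is Lemma \ref{lem:avg} with $\xi=v$ and $n$ the Lebesgue measure on a ball. The convergence \eqref{scat} follows from Proposition \ref{prop:Cook} and the boundedness of $f_1$.

For (ii), the dimension bound is \eqref{dim}, and \eqref{decomp} and \eqref{traj} are Proposition \ref{prop:ident}. By \eqref{decomp}, $\nu$ is absolutely continuous exactly when $\norm{f_\infty}_{L^1}=\norm{f_1}_{L^1}$. Given the local convergence, this is equivalent to convergence in $L^1(\R^6)$, which in turn implies convergence in $L^s(\R^6)$ for $s<\infty$. If $\iint|x-tv|^2f\lesssim t^\kappa$ with $0\le\kappa<2/3$, then $\int A_T^2\,dm\lesssim T^\kappa$. So $\beta\le\kappa/2<1/3$ a.e., and $\nu(\Sigma)=0$ by Proposition \ref{prop:dich}(b). The last assertion of (ii) is contained in Lemma \ref{lem:basic}.

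For (iii), Proposition \ref{prop:axi} places $\Sigma$ in the axis, which is $\nu$-null by Lemma \ref{lem:basic}. The conclusion follows from (ii) and Proposition \ref{prop:axi}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In \cite[Section 4]{FOPW}, the solution is obtained by transporting $\mu$ from $\tau=1/|t|=0$. The transport is along a Hamiltonian vector field of size $O(|z|+\langle\ln\tau\rangle^3)$, where $z$ is one of the phase space variables. So at finite times $f$ is continuous, compactly supported, and has the same $L^s$ norms as $f_{-\infty}$. By uniqueness, it is axisymmetric if $\mu$ is. Theorem \ref{main} therefore applies. The statements on norms follow from $\Omega_\#(dxdv)\le dy$ and, in the axisymmetric case, from the convergence in $L^s(\R^6)$.
\end{proof}

\end{document}
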